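# The constant in Bakry's Riesz transform theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a complete weighted Riemannian manifold with $\mathrm{Ric}_\varphi\ge -a^2g$, and let $R_a=d(a^2+L)^{-1/2}$. For $p\ge2$ we prove that, on real-valued functions,
$$\cot\frac{\pi}{2p}\le\|R_a\|_{p}<\cot\frac{\pi}{2p}+\frac1p .$$
This replaces the bounds $12(p-1)$ of Carbonaro–Dragičević and $2(p-1)$ of Bañuelos–Osękowski. In dimension at least two, the norm is strictly larger than that of the Hilbert transform for every $p\neq2$. On $\mathbb R^n$ this disproves a conjecture of Bañuelos. For $1<p<2$ we prove the bound $1/(p-1)$ without curvature assumptions and show that it is optimal in that generality.

## 1. Introduction

Let $(M,g)$ be a complete connected Riemannian manifold without boundary, of dimension $n\geq 1$. Let $\varphi\in C^\infty(M)$ and $d\mu=e^{-\varphi}d\mathrm{vol}$. We identify vector fields with 1-forms. We write $\operatorname{div}=-d^*$, with the adjoint taken in $L^2(\mu)$, and put $L=d^*d$ and $\mathrm{Ric}_\varphi=\mathrm{Ric}+\nabla^2\varphi$. For $a\ge0$ let
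$$R_a=d(a^2+L)^{-1/2},$$
with $R_0=0$ on $\ker L$. Let $q=p/(p-1)$ and $p^*=\max(p,q)$. Functions are real-valued unless stated otherwise, and $\|R_a\|_p$ is the norm from $L^p(M,\mu)$ to $L^p(T^*M,\mu)$. Always $\|R_a\|_2\le1$.

### Previous results

Bakry [Bak] proved that $\|R_a\|_p\le C(p)$ for $1<p<\infty$ when $\mathrm{Ric}_\varphi\ge-a^2g$. Carbonaro and Dragičević [CD] obtained $C(p)=12(p^*-1)$ from a bilinear embedding. The smallest constant I know of on general manifolds is $2(p^*-1)$, for $a=0$. It was stated by X.-D. Li [Li] and proved by Bañuelos and Osękowski [BO].

On $\mathbb R^n$, each component of $R=\nabla(-\Delta)^{-1/2}$ has the norm of the Hilbert transform, $\cot(\pi/2p^*)$ [Pic, IM]. For the full vector, the bound $2(p^*-1)$ is due to Bañuelos and Wang [BW]. For $p\ge2$, methods of rotation give fixed multiples of $\cot(\pi/2p)$ [IM, Pis]; see [LC] for Gauss space. Bañuelos [Ba2] recently showed that the Euclidean norm is asymptotic to $\cot(\pi/2p)$ as $p\to\infty$. He had conjectured that it equals $\cot(\pi/2p^*)$ for all $p$ [Ba1, Problem 6]; see also [BO, Introduction].

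For $1<p<2$, Chen, Jiang, Li and Li [CJLL] recently proved boundedness on every complete manifold, with a constant obtained by interpolation from a weak type estimate. They build on the obstacle method of Ouyang, Spector and Stockdale [OSS]; see also Ouhabaz [Ou].

### New results

For $p>2$ put
$$\alpha=\frac\pi{2p},\qquad \beta=\frac{\sin\alpha}{\cos^{p-1}\alpha},\qquad
\varepsilon_p=\frac{(1-\beta)^2}{p-1}\left(\frac1{p-1-p\beta/2}+\frac{\tan^2\alpha}{\beta}\right),\tag{1}$$
and $K_p=\sqrt{1+\varepsilon_p}\,\cot\alpha$.

**Theorem A.** *If $\mathrm{Ric}_\varphi\ge-a^2g$ and $p>2$, then*
$$\cot\frac\pi{2p}\le\|R_a\|_p\le K_p<\min\left\{\cot\frac\pi{2p}+\frac1p,\ \ 1.07\cot\frac\pi{2p},\ \ p-1\right\}.$$
*If $a=0$, the summand $\tan^2\alpha/\beta$ in (1) may be omitted.*

Thus $\|R_a\|_p=2p/\pi+O(1/p)$, uniformly in the manifold, the weight, the dimension and $a$. Some numerical values follow.

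| $p$ | lower bound | Theorem A, $a=0$ | Theorem A, any $a$ | [BO] | [CD] |
|---|---|---|---|---|---|
| 3 | 1.732 | 1.780 | 1.803 | 4 | 24 |
| 4 | 2.414 | 2.467 | 2.503 | 6 | 36 |
| 10 | 6.313 | 6.344 | 6.378 | 18 | 108 |

The factor $\sqrt{1+\varepsilon_p}$ cannot be replaced by $1$.

**Theorem B.** *On every complete weighted manifold of dimension $n\ge2$, for every $a\ge0$ and every $p\in(1,\infty)\setminus\{2\}$,*
$$\|R_a\|_p>\cot\frac{\pi}{2p^*}.$$
*In particular, Bañuelos's conjecture fails on $\mathbb R^n$ for every $n\ge2$ and every $p\ne2$.*

**Theorem C.**

1. *For $1<p<2$ and $a\ge0$, every complete weighted manifold satisfies $\|R_a\|_p\le1/(p-1)$. No smaller constant works for all complete surfaces, even with $\varphi=0$.*
2. *If $\mathrm{Ric}_\varphi\ge-a^2g$, then $\|R_af\|_p\le(p^*-1)\|f\|_p$ for all $1<p<\infty$ and all complex-valued $f$.*

Theorems A and B are the main contributions. The upper bounds in Theorem C come from optimising the method of [OSS, CJLL]. The same constant $p^*-1$ was recently obtained for the Beurling–Ahlfors transform in [Ag]. The exact best constant under Bakry's hypothesis remains open for $p\neq2$.

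The proof of Theorem A bypasses the bilinear embedding. We apply a slightly stretched version of Pichorides' function [Pic] directly to the Poisson extensions of $f$ and $R_af$. The key step is to split one second derivative into two parts. One is treated by the Cauchy–Riemann system and the other by Bochner's formula, with coefficients chosen so that all mixed derivatives of the Bellman function cancel.

## 2. The Bellman function

Fix $p>2$ and write $\varepsilon=\varepsilon_p$, $\lambda=\sqrt{1+\varepsilon}$ and $K=\lambda\cot\alpha>1$. For $u\in\mathbb R$ and $r\ge0$ define
$$V(u,r)=\frac\beta p\,(r^p-K^p|u|^p),\qquad
U(u,r)=\begin{cases}\frac1p\operatorname{Re}(r+i\lambda u)^p,& r\ge K|u|,\\[2pt] V(u,r),& r\le K|u|.\end{cases}$$
Writing $r+i\lambda u=\rho e^{i\theta}$, the cone $r\ge K|u|$ is $|\theta|\le\alpha$. On its boundary both expressions vanish, and both have $r$-derivative $\beta r^{p-1}$. Hence $U$ is $C^1$. For $r>0$ put
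$$m=\frac{U_r}r,\qquad h=m-\beta r^{p-2},\qquad k=\frac{2\beta}p\,r^{p-2}.$$

**Lemma 1.** *In each of the two regions the following hold.*

1. $k\le\beta r^{p-2}\le m\le r^{p-2}$, $\ U_{rr}\ge(p-1)m$, *and* $U_{uu}+U_{rr}\le0$.
2. $V\le U\le r^p/p$.
3. $uU_u+\beta\left(\frac{p-2}p r^p+\frac2pK^p|u|^p\right)\le(p-2)U$.
4. *For all real $\xi,S,y$, the quantity*
$$Q=(U_{uu}+U_{rr})\xi^2+2h\xi(S-y)-\big(U_{rr}-(p-1)k\big)S^2-(p-2)kSy-ky^2$$
*satisfies $Q\le\beta K^2r^{p-2}y^2$.*

*Proof.* (1) Outside the cone, $m=\beta r^{p-2}$ and $U_{rr}=(p-1)m$. Also
$$U_{uu}+U_{rr}=(p-1)\beta(r^{p-2}-K^p|u|^{p-2})\le0.$$
Inside the cone, $m=r^{p-2}b(\theta)$, where
$$b(\theta)=\frac{\cos(p-1)\theta}{\cos^{p-1}\theta},\qquad b'(\theta)=-(p-1)\frac{\sin(p-2)\theta}{\cos^p\theta}.$$
The even function $b$ decreases on $[0,\alpha]$ from $1$ to $\beta$. Since $\cos(p-1)\theta\le\cos(p-2)\theta\,\cos\theta$, we have
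$$U_{rr}=(p-1)\rho^{p-2}\cos(p-2)\theta\ge(p-1)m.$$
Finally, $U_{uu}+U_{rr}=-\varepsilon U_{rr}$ in the cone.

(2), (3) We have $U(u,0)\le0$ and $U_r\le r^{p-1}$, so $U\le r^p/p$. For fixed $u$, the function $h$ is nonnegative and nondecreasing in $r$. Therefore
$$Z:=U-V=\int_0^r s\,h(u,s)\,ds$$
satisfies $0\le2Z\le r^2h=rZ_r$. Euler's identity gives $uZ_u=pZ-rZ_r\le(p-2)Z$. With $V$ in place of $U$, (3) is an equality. Adding proves (3).

(4) By homogeneity take $r=1$. Completing the square in $y$ shows that the last three terms of $Q$ sum to at most $-(U_{rr}-p^2k/4)S^2$. By (1),
$$U_{rr}-\frac{p^2k}4\ge D:=(p-1)h+\frac{(p-2)\beta}2>0.$$
Maximising over $S$ and $y$ now gives
$$Q-\beta K^2y^2\le\left[U_{uu}+U_{rr}+h^2\Big(\frac1D+\frac1{\beta K^2}\Big)\right]\xi^2 .$$
Outside the cone $h=0$, so the bracket is nonpositive. Inside, $U_{uu}+U_{rr}\le-\varepsilon(p-1)(h+\beta)$. The function
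$$h\longmapsto\frac{h^2}{h+\beta}\left(\frac1{(p-1)h+(p-2)\beta/2}+\frac1{\beta K^2}\right)$$
is increasing on $[0,1-\beta]$. Since $K\ge\cot\alpha$, its value at $1-\beta$ is at most $(p-1)\varepsilon$. So the bracket is again nonpositive. ∎

If (4) is needed only for $y=0$, the term $1/(\beta K^2)$ does not occur. This gives the smaller constant for $a=0$.

## 3. Proof that $\|R_a\|_p\le K_p$

We use Bakry's theorem in qualitative form, $\|R_a\|_s<\infty$ for $1<s<\infty$, only to justify integrations and limits. It suffices to treat $f\in C_c^\infty(M)$.

### Step 1: the Cauchy–Riemann system

Let $A=(a^2+L)^{1/2}$. For $t>0$ put
$$u=e^{-tA}f,\qquad v=-R_au,\qquad r=|v|,\qquad y=-a^2A^{-1}u,$$
with $y=0$ if $a=0$. Below, $\nabla$ and $\operatorname{div}$ act on $M$ only. The spectral theorem gives
$$u_{tt}=a^2u-\operatorname{div}\nabla u,\qquad v_t=\nabla u,\qquad dv=0,\qquad \operatorname{div}v=y-u_t,\qquad\nabla y=a^2v.\tag{2}$$
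By elliptic regularity $u,v,y$ are smooth.

Let $\vec L=dd^*+d^*d$. By (2), $v_{tt}=\nabla u_t=(a^2+\vec L)v$. Bochner's formula and the curvature assumption give
$$\langle v,v_{tt}\rangle=a^2r^2+\mathrm{Ric}_\varphi(v,v)+|\nabla v|^2-\operatorname{div}(r\nabla r)\ \ge\ |\nabla v|^2-\operatorname{div}(r\nabla r).\tag{3}$$
Here $r\nabla r=\frac12\nabla|v|^2$ is smooth. Recall also Kato's inequality $|\nabla r|\le|\nabla v|$.

The subordination formula and Bakry's theorem give, for $2\le s<\infty$ and $j=1,2$,
$$\|u\|_s+\|v\|_s\le Ce^{-at},\qquad \|\partial_t^ju\|_s+\|\partial_t^jv\|_s\le Ct^{-j},\qquad\|y\|_s\le a\|u\|_s.\tag{4}$$

By completeness there are compactly supported Lipschitz cutoffs $0\le\chi_l\uparrow1$ with $\|\nabla\chi_l\|_\infty\to0$. Integrating (3) against $\chi_l^2$ gives
$$\|\chi_l\nabla v\|_2^2\le\|v\|_2\|v_{tt}\|_2+2\|\nabla\chi_l\|_\infty\|v\|_2\|\chi_l\nabla v\|_2.$$
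Hence $\nabla v\in L^2$ for each $t$.

### Step 2: a pointwise inequality

Evaluate $U,m,k,h$ at $(u,r)$ and set
$$X=-U_u\nabla u+(2m-k)\,u_t\,v+(m-k)\,r\nabla r+k\,y\,v .$$
We claim that, almost everywhere on $M\times(0,\infty)$,
$$\partial_t^2\,U(u,r)\le\operatorname{div}X+a^2uU_u+\beta K^2r^{p-2}y^2.\tag{5}$$

First consider regularity. Since $p>2$, the quantities $U_u$, $mv$ and $kv$ are locally Lipschitz functions of $(u,v)$. Hence $X$ and $\partial_tU=U_uu_t+\langle mv,v_t\rangle$ are locally Lipschitz.

Two Lipschitz functions have the same derivatives almost everywhere on the set where they agree. So on $\{r=K|u|>0\}$ we may differentiate using the formula $U=V$.

On $\{v=0\}$ the derivatives of $mv$ and $kv$ vanish. There
$$\partial_t^2U=\operatorname{div}X+a^2uU_u+U_{uu}(u_t^2+|\nabla u|^2),$$
and $U_{uu}\le0$, so (5) holds.

Now assume $r>0$ and put $\xi=u_t$ and $\eta=\langle v,\nabla r\rangle/r$. By (2), $rr_t=\langle v,\nabla u\rangle$ and $|v_t|=|\nabla u|$. The chain rule gives
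$$\partial_t^2U=U_{uu}\xi^2+2U_{ur}\xi r_t+U_{rr}r_t^2+m(|\nabla u|^2-r_t^2)+U_uu_{tt}+m\langle v,v_{tt}\rangle.\tag{6}$$
In the last term we split $m=(2m-k)-(m-k)$. We will use
$$rm_u=U_{ur},\qquad rm_r=U_{rr}-m,\qquad rk_r=(p-2)k.$$

The equation for $u$ gives
$$U_uu_{tt}=-\operatorname{div}(U_u\nabla u)+a^2uU_u+U_{uu}|\nabla u|^2+U_{ur}\langle\nabla u,\nabla r\rangle.\tag{7}$$
From $v_{tt}=\nabla\xi$ and $\operatorname{div}v=y-\xi$ we get
$$\begin{aligned}(2m-k)\langle v,v_{tt}\rangle={}&\operatorname{div}\big((2m-k)\xi v\big)+(2m-k)\xi(\xi-y)\\&-2U_{ur}\xi r_t-\big(2U_{rr}-2m-(p-2)k\big)\xi\eta.\end{aligned}\tag{8}$$
Since $m\ge k$, inequality (3) and Kato's inequality give
$$\begin{aligned}-(m-k)\langle v,v_{tt}\rangle\le{}&\operatorname{div}\big((m-k)r\nabla r\big)-U_{ur}\langle\nabla u,\nabla r\rangle\\&-\big(U_{rr}-(p-1)k\big)|\nabla r|^2.\end{aligned}\tag{9}$$
Finally, (2) gives
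$$0=\operatorname{div}(kyv)-a^2kr^2-ky(y-\xi)-(p-2)ky\eta.\tag{10}$$

Insert (7)–(9) in (6) and add (10). All terms containing $U_{ur}$ cancel. By Lemma 1(1) and $|r_t|\le|\nabla u|$,
$$U_{uu}|\nabla u|^2+U_{rr}r_t^2+m(|\nabla u|^2-r_t^2)\le(U_{uu}+U_{rr})|\nabla u|^2\le0.$$
Also $U_{rr}\ge(p-1)k$, $|\nabla r|^2\ge\eta^2$ and $a^2kr^2\ge0$. Therefore $\partial_t^2U-\operatorname{div}X-a^2uU_u$ is at most
$$\begin{aligned}&(U_{uu}+2m-k)\xi^2-\big(2U_{rr}-2m-(p-2)k\big)\xi\eta-\big(U_{rr}-(p-1)k\big)\eta^2\\&\qquad-2(m-k)\xi y-(p-2)ky\eta-ky^2.\end{aligned}$$
Substitute $\eta=S-\xi$ and use $2m-pk=2h$. The expression becomes exactly the quantity $Q$ of Lemma 1(4). This proves (5).

### Step 3: integration

Let $E(t)=\int_MU(u,r)\,d\mu$. By (4) and (6), $\partial_tU$ and $\partial_t^2U$ are integrable on $M\times[t_0,t_1]$ whenever $0<t_0<t_1<\infty$. Hence $E'$ is locally absolutely continuous, and $E''=\int\partial_t^2U\,d\mu$ almost everywhere.

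For fixed $t$,
$$|X|\le C(|u|+r)^{p-1}\big(|\nabla u|+|u_t|+|\nabla v|+|y|\big).$$
Both factors lie in $L^2$. So $X\in L^1$, and $\int\chi_l\operatorname{div}X\,d\mu\to0$.

Hölder's inequality, $\|y\|_p\le a\|u\|_p$ and Young's inequality give
$$\int K^2r^{p-2}y^2\,d\mu\le a^2\int\Big(\frac{p-2}pr^p+\frac2pK^p|u|^p\Big)d\mu .$$
Integrating (5) against $\chi_l$, letting $l\to\infty$ and applying Lemma 1(3), we obtain
$$E''\le c^2E,\qquad c=a\sqrt{p-2}.$$

Thus $G=e^{ct}(E'-cE)$ is nonincreasing. By (4), $|E|\le Ce^{-pat}$ and $|E'|\le Ct^{-1}e^{-(p-1)at}$. So $G(t)\to0$ as $t\to\infty$, also when $a=0$. Hence $G\ge0$, which means that $e^{-ct}E(t)$ is nondecreasing.

As $t\to\infty$, $v$ tends to $0$ in $L^2$ by the spectral theorem and stays bounded in $L^{2p}$. So $E(t)\le\|v\|_p^p/p\to0$. It follows that $E(t)\le0$ for all $t>0$. Since $V\le U$,
$$\|R_ae^{-tA}f\|_p\le K\|e^{-tA}f\|_p\le K\|f\|_p .$$
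Letting $t\to0$ completes the proof. ∎

## 4. The size of $K_p$

We first show that $\beta\ge3/(2p-1)$.

If $2<p\le3$, the function $\tau\mapsto\operatorname{Im}(1+i\tau)^{p-1}$ is convex on $[0,\tan\alpha]$. Its integral over this interval is $1/p$, and its endpoint values are $0$ and $\beta\cot\alpha$. Hence $\beta\ge2/p\ge3/(2p-1)$.

If $p\ge3$, use $\tan\alpha\ge\alpha+\alpha^3/3$ and $\cos\alpha\le e^{-\alpha^2/2}$ to get
$$\beta=\tan\alpha\,\cos^{2-p}\alpha\ge\alpha\Big(1+\frac{3p-4}6\alpha^2\Big)\ge\frac3{2p}\Big(1+\frac2{3p}\Big)\ge\frac3{2p-1}.$$

Put $s=p-2$ and $x=1-\beta$, so that $0\le x\le2s/(2s+3)$. Since $\tan^2\alpha/\beta\le\tan\alpha\le2/p$,
$$\varepsilon_p\le\frac1{s+1}\Big(\frac{2x^2}{s+px}+\frac{2x^2}p\Big)\le\frac{8s\,J}{(s+1)(2s+3)},\qquad J=\frac{6s^2+14s+6}{(4s+7)(2s+3)(s+2)}.$$
Clearing denominators shows that
$$J\le\frac3{4(s+2)},\qquad J\le\frac16,\qquad J\le\frac{2s+3}{21}.$$
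The first and third follow by comparing coefficients. The second reduces to $8s^3+(6s^2-11s+6)\ge0$, and the quadratic has negative discriminant. These three bounds give, respectively,
$$\varepsilon_p\le\frac3{p^2},\qquad \varepsilon_p\le\frac4{3(5+2\sqrt6)}<0.14,\qquad\varepsilon_p\le\frac{8s}{21(s+1)}.$$

Now $K_p\le(1+\varepsilon_p/2)\cot\alpha$. The first bound and $\cot\alpha<2p/\pi$ give $K_p<\cot\alpha+1/p$. The second gives $K_p<1.07\cot\alpha$.

The Laurent series of the cotangent shows that $p\mapsto\cot(\pi/2p)$ is concave, so $\cot\alpha\le1+\pi s/4$. The third bound then gives
$$K_p\le1+\Big(\frac\pi4+\frac4{21}\Big)s<p-1.$$

## 5. Lower bounds

The next lemma is a standard blow-up argument. Since $\|R\|_{L^p(\mathbb R^n)}\ge\cot(\pi/2p^*)$ by [Pic, IM], it completes the proof of Theorem A. It also reduces Theorem B to $\mathbb R^n$.

**Lemma 2.** *On any complete weighted manifold of dimension $n$, $\|R_a\|_p\ge\|R\|_{L^p(\mathbb R^n)}$.*

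*Proof.* Fix a small normal ball around a point $o$. Define
$$J_\delta F(\exp_ox)=\delta^{-n/p}e^{\varphi(o)/p}F(x/\delta)$$
on this ball, and $J_\delta F=0$ elsewhere. The operators $J_\delta:L^p(\mathbb R^n)\to L^p(\mu)$ are uniformly bounded, and $\|J_\delta F\|_p\to\|F\|_p$ as $\delta\to0$.

Let $H=-\sum\partial_j^2$ and $H_\delta=\delta^2(a^2+L)$. For $\phi\in C_c^\infty(\mathbb R^n)$,
$$\|H_\delta J_\delta\phi-J_\delta H\phi\|_p\to0,\qquad\delta\|dJ_\delta\phi\|_p\to\|\nabla\phi\|_p.$$
For $s>0$, the space $(s+H)C_c^\infty$ is dense in $L^p$, and $\|(s+H_\delta)^{-1}\|_p\le1/s$. Hence $(s+H_\delta)^{-1}J_\delta F-J_\delta(s+H)^{-1}F\to0$ in $L^p$ for every $F\in L^p$.

Apply the formula $H^{1/2}=\frac1\pi\int_0^\infty s^{-1/2}(s+H)^{-1}H\,ds$ to $\phi$, and its analogue for $H_\delta$ to $J_\delta\phi$. The integrands have norm at most $Cs^{-1/2}\min(1,1/s)$. By dominated convergence, $\|H_\delta^{1/2}J_\delta\phi\|_p\to\|H^{1/2}\phi\|_p$.

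Thus $\|\nabla\phi\|_p\le\|R_a\|_p\|H^{1/2}\phi\|_p$. This extends to Schwartz functions, whose images under $H^{1/2}$ are dense in $L^p$. ∎

### Proof of Theorem B

Suppose that $n\ge2$, $p\ne2$ and $\|R\|_{L^p(\mathbb R^n)}\le C:=\cot(\pi/2p^*)$. We show that Pichorides' function must then satisfy a Jensen inequality, and that it does not. Step 1 imitates the quasiconvex envelope of the calculus of variations. The failure of a planar mean value inequality in higher dimensions is in the spirit of Wolff [Wo].

**Step 1: an envelope.** Let $\mathcal T$ be the space of real trigonometric polynomials on $\mathbb R^2$ with arbitrary nonzero frequencies, and let $\mathbb M$ denote the mean value. The multiplier $R$ acts on $\mathcal T$. Write
$$\tilde f=(f,Rf),\qquad V_0(u,v)=|v|^p-C^p|u|^p\quad\text{on }\mathbb R\times\mathbb R^2.$$

Regard $f\in\mathcal T$ as a function on $\mathbb R^n$. Apply the assumed bound to $f(x)\chi(\delta x)$, with $\chi$ real and $\hat\chi\in C_c^\infty$, and let $\delta\to0$. The symbol of $R$ is smooth near the frequencies of $f$, so we obtain $\mathbb MV_0(\tilde f)\le0$.

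Define
$$W(z)=\sup_{f\in\mathcal T}\mathbb M\,V_0(z+\tilde f)\in(-\infty,\infty].$$
Then $W\ge V_0$ and $W(0)=0$. The function $W$ is lower semicontinuous and homogeneous of degree $p$. It is even and invariant under orthogonal maps of $v$, so it depends only on $|u|$ and $|v|$.

We claim that if $f\in\mathcal T$ and $\nu$ is the distribution of $F=z+\tilde f$ under $\mathbb M$, then
$$\int W\,d\nu\le W(z).\tag{11}$$

Take $f_1,\dots,f_N\in\mathcal T$ and real polynomials $P_1,\dots,P_N$ on $\mathbb R^3$. For large $j$, the function
$$g_j(x)=f(x)+\sum_iP_i(F(x))f_i(jx)$$
belongs to $\mathcal T$. Since the symbol of $R$ is homogeneous of degree zero,
$$z+\tilde g_j(x)-F(x)-\sum_iP_i(F(x))\tilde f_i(jx)\to0\quad\text{uniformly}.$$
For trigonometric polynomials $B_1,B_2$ we have $\mathbb M[B_1(x)B_2(jx)]=\mathbb MB_1\,\mathbb MB_2$ for large $j$. Approximating $V_0$ by polynomials on compact sets, we conclude that
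$$\int\mathbb M\,V_0\Big(w+\sum_iP_i(w)\tilde f_i\Big)d\nu(w)\le W(z).$$

Let the $P_i$ converge in $L^p(\nu)$ to the indicators of a Borel partition. For a suitable partition this gives
$$\int\max_i\mathbb MV_0(w+\tilde f_i)\,d\nu(w)\le W(z).$$
A supremum of continuous functions on $\mathbb R^3$ is the supremum of a countable subfamily. Monotone convergence now proves (11).

**Step 2: identifying $W$ in a cone.** Apply (11) with $f=c\sin x_1$, for which $Rf=c\cos x_1\,e_1$. It shows that $(u,r)\mapsto W(u,re_1)$ is superharmonic on $\mathbb R^2$.

Write this function as $\rho^pw(\theta)$. Measure $\theta$ from the positive $r$-axis if $p>2$, and from the positive $u$-axis if $p<2$. In both cases $V_0$ vanishes on the rays $\theta=\pm\alpha$, where $\alpha=\pi/2p$. Hence $w(\pm\alpha)\ge0$.

Superharmonicity says that $\sigma=-(w''+p^2w)$ is a nonnegative measure. In particular $w$ is continuous. Integration by parts gives
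$$\int_{(-\alpha,\alpha)}\cos p\theta\,d\sigma=-p\big(w(\alpha)+w(-\alpha)\big)\le0 .$$
So $\sigma=0$ on $(-\alpha,\alpha)$. Since $w$ is even, $w=c_0\cos p\theta$ there for some constant $c_0$.

**Step 3: the case $p<2$.** The mean of $w$ is nonpositive because $W(0)=0$. Outside the arcs $|\theta|\le\alpha$ and $|\theta-\pi|\le\alpha$ we have $w>0$, because $V_0>0$ there. Hence $c_0<0$.

Apply (11) at $z=(\cos\theta,\sin\theta\,e_1)$, where $0<\theta<\alpha$, with $f=\delta\sin x_2$. The terms of order $\delta^2$ give
$$0\ge W_{uu}+\frac{W_r}r=c_0\,p\left[(p-1)\cos(p-2)\theta-\frac{\sin(p-1)\theta}{\sin\theta}\right].$$
The bracket is negative, because $\sin(p-1)\theta>(p-1)\sin\theta$. This is a contradiction.

**Step 4: the case $p>2$.** Now $c_0\ge V_0(0,e_1)=1$. Let $U(u,r)=\frac1p\operatorname{Re}(r+iu)^p$. By (11),
$$\mathbb M\,U(f,|e_1+Rf|)\le\frac1p\tag{12}$$
whenever $(f,|e_1+Rf|)$ stays in a compact subset of the open cone $|\theta|<\alpha$. By uniform approximation, this holds also for smooth doubly periodic $f$ of mean zero with the same property.

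In this step, integrals are averages over $x\in[-\pi,\pi]$, a prime denotes $d/dx$, and $\Lambda=|d/dx|$. If $F$ extends holomorphically to the disc in the variable $e^{ix}$, then $\operatorname{Im}F'=\Lambda\operatorname{Re}F$.

For $0<s<1$ define
$$\zeta=\rho e^{i\theta}=\Big(\frac{1+se^{ix}}{1-se^{ix}}\Big)^{1/p},\qquad\Psi=\zeta\log\zeta,\qquad\Xi=\zeta^{p-1}\Big(\log\zeta+\frac{p-2}{p-1}\Big),$$
and $\psi=\operatorname{Re}\Psi$. Then $|\theta|<\alpha$, $\int\zeta=\int\zeta^p=1$ and $\int\psi=0$. Moreover $\Xi'=(p-1)\zeta^{p-2}\Psi'$.

For $\kappa>0$ let $h_\kappa=(\Lambda^2+\kappa^2)^{1/2}\psi$ and
$$f=\operatorname{Im}\zeta(x_1)+\delta\,h_\kappa(x_1)\cos\kappa x_2 .$$
Then
$$e_1+Rf=\big(\operatorname{Re}\zeta+\delta\psi'\cos\kappa x_2,\ -\delta\kappa\psi\sin\kappa x_2\big).$$
At $\delta=0$ there is equality in (12), and the term linear in $\delta$ has mean zero. The term of order $\delta^2$ must therefore be nonpositive:
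$$I(\kappa):=\int\Big(U_{uu}h_\kappa^2+2U_{ur}h_\kappa\psi'+U_{rr}\psi'^2+\kappa^2\frac{U_r}r\psi^2\Big)\le0.\tag{13}$$
Here the derivatives of $U$ are evaluated at $r+iu=\zeta$.

Since $\psi'+i\Lambda\psi=\Psi'$, the mean value property gives
$$I(0)=(p-1)\operatorname{Re}\int\zeta^{p-2}(\Psi')^2=0.$$
Furthermore,
$$h_\kappa=\Lambda\psi+\tfrac12\kappa^2\Lambda^{-1}\psi+O(\kappa^4),\qquad U_{uu}\Lambda\psi+U_{ur}\psi'=-\operatorname{Im}\Xi'=-\Lambda\operatorname{Re}\Xi .$$
Hence $I(\kappa)=\kappa^2\mathcal F+O(\kappa^4)$, where
$$\mathcal F=\int\psi\Big(\frac{U_r}r\psi-\operatorname{Re}\Xi\Big).$$

Substitute $\psi=\rho\cos\theta\,(\log\rho-\theta\tan\theta)$ and $U_r/r=\rho^{p-2}\cos(p-1)\theta/\cos\theta$. This gives
$$\mathcal F=\int\rho^p(\log\rho-\theta\tan\theta)\,\gamma(\theta),\qquad\gamma(\theta)=\theta\sin(p-2)\theta-\frac{p-2}{p-1}\cos\theta\cos(p-1)\theta .$$
With $b=\pi/p<\pi/2$, the partial fraction expansion of the cotangent yields
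$$\frac{\gamma(\alpha)}{\alpha\sin b}=\cot b-\frac1b+\frac1{\pi-b}=\sum_{j\ge1}\Big(\frac1{j\pi+b}-\frac1{(j+1)\pi-b}\Big)>0.$$

Let $s\to1$ and put $T=\log\frac1{1-s}$. For $|x|\le\pi/2$ we have $\rho\geq1$ and $\rho^p\asymp(1-s+|x|)^{-1}$. Elsewhere $\rho\le1$, and there the integrand of $\mathcal F$ is bounded uniformly in $s$. Consequently, for some $c>0$ and all large $T$,
$$\int\rho^p=O(T),\qquad\max\log\rho=O(T),\qquad\int\rho^p\log\rho\ge cT^2.$$
Since $\gamma$ is smooth and even, $\gamma(\theta)-\gamma(\alpha)=O(\cos p\theta)$ on $[-\alpha,\alpha]$. Also $\int\rho^p\cos p\theta=1$. Therefore
$$\mathcal F=\gamma(\alpha)\int\rho^p\log\rho+O(T),$$
which is positive for $s$ close to $1$. Fix such an $s$. Then $I(\kappa)>0$ for small $\kappa$, contradicting (13). ∎

## 6. Proof of Theorem C

The decomposition below is that of [OSS, CJLL], written for vector bundles. The comparison (14) is of the type found by Brezis and Strauss [BS]. Integration over levels is the device by which Burkholder's function is produced in [BM].

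**Proposition 3.** *Let $E,F$ be Euclidean vector bundles over $M$. Let $A\ge c>0$ be self-adjoint on $L^2(E)$, with $|e^{-tA}w|\le Q_t|w|$ for some symmetric sub-Markov operators $Q_t$. Let $D:\operatorname{Dom}A\to L^2(F)$ be linear, with $\|Dw\|_2\le\|Aw\|_2$ and $Dw=0$ almost everywhere on $\{w=0\}$. Then for $1<p<2$ and $f\in L^2\cap L^p$,*
$$\|DA^{-1}f\|_p\le\frac1{p-1}\|f\|_p.$$

*Proof.* Fix $\tau>0$, and write $(\cdot,\cdot)$ for the $L^2$ inner product. For $\delta>0$, the map $w\mapsto w/\max(\delta,|w|/\tau)$ is the Lipschitz gradient of a convex function. Minimising the corresponding coercive convex functional gives $w_\delta\in\operatorname{Dom}A$ with
$$Aw_\delta+h_\delta=f,\qquad h_\delta=\frac{w_\delta}{\max(\delta,|w_\delta|/\tau)}.$$

Let $\Phi$ be convex on $[0,\infty)$ with $0\le\Phi(s)\le Cs^2$, and let $\Phi'$ be its right derivative. Put
$$\omega=\Phi'(|h_\delta|)\frac{w_\delta}{|w_\delta|},\qquad\Theta(s)=\int_0^s\Phi'\big(\min(\sigma/\delta,\tau)\big)\,d\sigma,$$
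with $\omega=0$ where $w_\delta=0$. Pointwise, $\omega$ is a subgradient of $\Theta(|\cdot|)$ at $w_\delta$. By Jensen's inequality,
$$(\omega,e^{-tA}w_\delta-w_\delta)\le\int\Theta(Q_t|w_\delta|)-\int\Theta(|w_\delta|)\le0 .$$
Dividing by $t$ and letting $t\to0$ gives $(\omega,f-h_\delta)\ge0$. Since $\omega$ is also a subgradient of $\Phi(|\cdot|)$ at $h_\delta$,
$$\int\Phi(|h_\delta|)\le\int\Phi(|f|).\tag{14}$$
In particular $\|h_\delta\|_2\le\|f\|_2$.

Let $w_\delta^\circ=w_\delta-\delta h_\delta$. Pointwise, $|h_\delta|\le\tau$ and $\langle h_\delta,w^\circ_\delta\rangle=\tau|w^\circ_\delta|$. Hence $(h_\delta-h_\eta,w^\circ_\delta-w^\circ_\eta)\ge0$ for $\delta,\eta>0$, and so
$$c\|w_\delta-w_\eta\|_2^2\le-(h_\delta-h_\eta,w_\delta-w_\eta)\le2(\delta+\eta)\|f\|_2^2 .$$
Along a sequence $\delta\to0$ we therefore have $w_\delta\to w$ strongly and $h_\delta\to h$ weakly in $L^2$.

The limits satisfy $w\in\operatorname{Dom}A$, $Aw+h=f$ and $|h|\le\tau$. By convexity, (14) holds for $h$. Fatou's lemma gives $\tau\|w\|_1\le(h,w)$, so $|h|=\tau$ almost everywhere on $\Omega=\{w\ne0\}$.

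Now choose
$$\Phi_\tau(s)=\begin{cases}s^2,&s\le\tau/q,\\ 2\tau s-(1-p^{-2})\tau^2,&s\ge\tau/q.\end{cases}$$
This function is convex, dominates $s^2$ on $[0,\tau]$, and satisfies $\Phi_\tau(\tau)=(1+p^{-2})\tau^2$. Off $\Omega$ we have $DA^{-1}f=DA^{-1}h$. Therefore
$$\int\min\Big(|DA^{-1}f|^2,\frac{\tau^2}{p^2}\Big)\le\frac{\tau^2}{p^2}\mu(\Omega)+\|h\|_2^2\le\int\Phi_\tau(|h|)\le\int\Phi_\tau(|f|).$$

Integrate against $\tau^{p-3}d\tau$. Direct computation gives
$$\int_0^\infty\min\Big(s^2,\frac{\tau^2}{p^2}\Big)\tau^{p-3}d\tau=\frac{2(ps)^p}{p^3(2-p)},\qquad\int_0^\infty\Phi_\tau(s)\,\tau^{p-3}d\tau=\frac{2(qs)^p}{p^3(2-p)}.$$
Thus $p\|DA^{-1}f\|_p\le q\|f\|_p$, and $q/p=1/(p-1)$. ∎

### The upper bounds

Let $a>0$. For $p<2$, apply Proposition 3 with $A=(a^2+L)^{1/2}$ and $D=d$. The condition on $\{w=0\}$ is the usual locality of Sobolev derivatives.

For $p>2$ and $\mathrm{Ric}_\varphi\ge-a^2g$, apply it with exponent $q$ to 1-forms, with $A=(a^2+\vec L)^{1/2}$ and $D=d^*$. By ellipticity, $\operatorname{Dom}A\subset W^{1,2}_{\rm loc}$. By [Bak] (see also [CD, Lemma 2]),
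$$|e^{-tA}w|\le e^{-t\sqrt L}|w|,\qquad e^{-tA}d=d\,e^{-t(a^2+L)^{1/2}}.$$
The first relation is the required domination. The second shows that $DA^{-1}=R_a^*$. Duality gives the bound $1/(q-1)=p-1$.

Tensoring the bundles with $\mathbb R^2$ covers complex-valued functions. The case $a=0$ follows from Fatou's lemma, since $R_af\to R_0f$ in $L^2$ as $a\to0$.

### Sharpness for $1<p<2$

Suppose that, for some fixed $a$, the bound $\|R_a\|_p\le C$ holds on all complete unweighted surfaces. By rescaling the metric and letting $a\to0$, we may assume $a=0$.

Fix $0<N<1$ and put $\sigma_\delta(s)=(\delta^2+N^2s^2)^{(N-1)/2N}$. For $\delta>0$, the metric
$$\sigma_\delta^{-2}ds^2+\sigma_\delta^2\,d\theta^2$$
on $\mathbb R\times S^1$ is complete and has area element $ds\,d\theta$. On functions of $s$, its Laplacian is the operator $L_\delta$ associated with the form $\int\sigma_\delta^2|w'|^2ds$.

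These forms increase as $\delta\downarrow0$. By the monotone convergence theorem for closed forms [Si], $L_\delta\to L_0$ in the strong resolvent sense, where $L_0$ is associated with $\int\sigma_0^2|w'|^2ds$.

For $f\in L^1\cap L^2(\mathbb R)$ and $\eta>0$, let $w_\delta=(\eta+L_\delta^{1/2})^{-1}f$. Our assumption gives
$$\|\sigma_\delta w_\delta'\|_p\le C\|f-\eta w_\delta\|_p.$$
As $\delta\to0$, $w_\delta$ tends to $w_0$ in $L^2$ and is bounded in $L^1$, so it converges in $L^p$. By lower semicontinuity the inequality holds for $\delta=0$. Since $\ker L_0=0$, the same interpolation shows that $\eta w_0\to0$ in $L^p$ as $\eta\to0$. Hence
$$\|\mathcal Bf\|_p\le C\|f\|_p,\qquad \mathcal B=\sigma_0\partial_sL_0^{-1/2}.$$

Change variables by $s=\operatorname{sgn}(x)|x|^N/N$. The measure becomes $|x|^{N-1}dx$, and $\sigma_0\partial_s$ becomes $\partial_x$. The operator $L_0$ becomes $-\partial_x^2-\frac{N-1}x\partial_x$. The functions $G_t=t^{-N/2}e^{-x^2/4t}$ lie in its domain and satisfy $e^{-\tau L_0}G_t=G_{t+\tau}$.

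Put $f_T=\int_1^Tt^{N/2q-1}G_t\,dt$. Then
$$|\mathcal Bf_T|=\frac1{\sqrt\pi}\int_1^T\!\!\int_0^\infty t^{N/2q-1}\tau^{-1/2}|\partial_xG_{t+\tau}|\,d\tau\,dt .$$
If the range $[1,T]$ is replaced by $(0,\infty)$, the two expressions become $c_1|x|^{-N/p}$ and $c_2|x|^{-N/p}$, where
$$c_1=2^{N/p}\,\Gamma\Big(\frac N{2p}\Big),\qquad c_2=2^{N/p}\,\frac{\Gamma(\frac N{2q})\,\Gamma(\frac N{2p}+\frac12)}{\Gamma(\frac N{2q}+\frac12)}.$$

The regions $|x|\le1$ and $|x|\ge\sqrt T$ contribute $O(1)$ to $\|f_T\|_p^p$, the latter by scaling. So $\|f_T\|_p^p\le c_1^p\log T+O(1)$.

Again by scaling, for each $\epsilon>0$ there is $B$, independent of $T$, such that
$$|\mathcal Bf_T(x)|\ge(1-\epsilon)c_2|x|^{-N/p}\qquad\text{for }B\le|x|\le\sqrt T/B.$$
Letting $T\to\infty$ and then $\epsilon\to0$ gives $C\ge c_2/c_1$. Finally, $c_2/c_1\to q/p=1/(p-1)$ as $N\to0$. ∎
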